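\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,enumitem,natbib}
\usepackage[margin=2.5cm]{geometry}
\usepackage[colorlinks,linkcolor=red,citecolor=blue,urlcolor=blue,breaklinks]{hyperref}

\newtheorem{thm}{Theorem}
\newtheorem{prop}{Proposition}
\newtheorem{lemma}{Lemma}

\newcommand{\E}{\mathbb{E}}
\newcommand{\Pn}{\mathbb{P}_n}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Lat}{\mathbb{L}}
\newcommand{\M}{\mathcal{M}}
\newcommand{\F}{\mathcal{F}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\one}{\mathbf{1}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title{Exact rates for isotonic regression in general dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We determine, up to universal constants, the worst-case risk of the isotonic least squares estimator on a cubic lattice of $n$ points in $d\geq 2$ dimensions, for every $n$, every $d$ and every bound on the signal. For signals bounded by one, this risk has order $d^{-1/2}n^{-1/d}$ when $d\geq 3$, and $n^{-1/2}\log^{3/4}n$ when $d=2$. We also prove that the minimax risk has order $d^{-1/2}n^{-1/d}$ for all $d\geq 2$. Least squares is therefore rate optimal, with no logarithmic loss, in three or more dimensions, and is not rate optimal in two. The statistical dimension of the monotone cone is shown to have order $d^{-1}n^{1-2/d}$ for $d\geq 3$ and $\log^{7/2}n$ for $d=2$, which leads to sharp oracle inequalities whose remainder terms cannot be improved for any number of constant pieces. For each fixed $d$, we obtain the same rates under random designs, where the worst-case results hold in both the empirical and the population $L_2$ loss.
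\end{abstract}

\section{Introduction}
\label{Sec:Intro}

Monotonicity in each covariate can often be defended in applications where a parametric or additive form cannot, and it leads to an estimator that needs no tuning; \citet{RWD1988} give an account of the classical theory. Write $x\preceq y$ if $x_j\leq y_j$ for all $j$, and let $\F_d$ be the class of Borel functions $f:[0,1]^d\to\R$ such that $f(x)\leq f(y)$ whenever $x\preceq y$. We consider the model
\[
Y_i=f_0(X_i)+\epsilon_i,\qquad i=1,\ldots,n,
\]
in which the errors are independent $N(0,1)$ variables, independent of the fixed or random design points $X_1,\ldots,X_n$. The least squares estimator $\hat f_n$ minimises $\sum_i\{Y_i-f(X_i)\}^2$ over $\F_d$, and its empirical risk is
\[
R(\hat f_n,f_0):=\E\biggl[\frac1n\sum_{i=1}^n\{\hat f_n(X_i)-f_0(X_i)\}^2\biggr].
\]
For a finite set $S\subset\R^d$, let $\M(S)$ be the cone of \emph{isotonic} vectors, that is, those $\theta\in\R^S$ with $\theta_x\leq\theta_y$ whenever $x\preceq y$. If $S$ is the design, then the vector $\hat\theta_n$ of fitted values is the projection of $Y$ onto $\M(S)$. For fixed designs we write $\theta_0$ for the mean of $Y$ and $R(\hat\theta_n,\theta_0)$ for the risk. Our fixed design will be the lattice $\Lat_{d,n}:=\{1,\ldots,n_1\}^d$, with $n=n_1^d$ and $n_1\geq2$, which we identify with $n_1^{-1}\Lat_{d,n}\subset(0,1]^d$ when convenient.

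For $d=1$, the worst-case risk over bounded signals has order $n^{-2/3}$ \citep{Zhang2002}, and the risk is at most $(k/n)\log(en/k)$ for signals with $k$ constant pieces \citep{CGS2015,Bellec2018}. In higher dimensions, the corresponding rates have been known only up to powers of $\log n$. Extending the bivariate results of \citet{CGS2018}, \citet{HWCS2019} proved that
\begin{equation}
\label{Eq:HWCS}
\sup_{\theta_0\in\M(\Lat_{d,n}),\,\|\theta_0\|_\infty\leq1}R(\hat\theta_n,\theta_0)\leq Cn^{-1/d}\log^4n
\end{equation}
for all $d\geq2$, and that no estimator can do better than $c_dn^{-1/d}$. They also obtained an oracle inequality with remainder term $(k/n)^{2/d}\log^8(en/k)$ for signals with $k$ hyperrectangular pieces, and analogues of these results for random designs.

Later work has narrowed the gap. \citet[Proposition~2]{PS2022} replaced $\log^4n$ in~\eqref{Eq:HWCS} with $\log^{5/2}n$, and suggested that the known value of $c_d$, of order $(d-1)^{-(d-1)}$, could be improved. For random designs, \citet{Han2021} reduced the logarithmic factor, without removing it, through bounds on empirical processes indexed by sets. \citet{DZ2020} studied a different procedure, the block estimator, and showed that its risk is at most $C_dn^{-1/d}$ for $d\geq3$ and $Cn^{-1/2}\log n$ for $d=2$. To our knowledge, it has remained open for every $d\geq2$ whether least squares attains the minimax rate, and for $d=2$ the minimax rate itself has not been identified.

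This paper settles both questions. With universal constants,
\begin{equation}
\label{Eq:Main}
\sup_{\theta_0\in\M(\Lat_{d,n}),\,\|\theta_0\|_\infty\leq1}R(\hat\theta_n,\theta_0)\asymp
\begin{cases}
n^{-1/2}\log^{3/4}n&\text{if $d=2$,}\\
d^{-1/2}n^{-1/d}&\text{if $d\geq3$,}
\end{cases}
\end{equation}
while the minimax risk has order $d^{-1/2}n^{-1/d}$ for all $d\geq2$. We also find the order of the worst-case risk under every other bound on $\|\theta_0\|_\infty$, the optimal remainder term in the oracle inequality, and the exact rates for random designs. Two aspects of these results deserve comment.
\begin{enumerate}
\item For $d\geq3$, the entropy integral of the class diverges polynomially, which is the regime in which global empirical risk minimisation can fail \citep{BM1993}. Nevertheless, least squares loses only a constant factor, and this factor does not grow with $d$.
\item For $d=2$, where the class is smaller, least squares is suboptimal by a factor of order $\log^{3/4}n$. The exponent comes from the up-right matching theorem \citep{Shor1986,LS1989}. The loss can be avoided by restricting the least squares criterion to a sieve of dyadic step functions.
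\end{enumerate}

Our proofs build on several earlier ideas. Truncation of the estimator was used by \citet{HWCS2019} and \citet{PS2022}, and the reduction to upper sets by \citet{Han2021}. The passage from an $\ell_2$ constraint to local $\ell_\infty$ constraints on dyadic boxes follows \citet{CGS2018}. \citet{HWCS2019} cut the lattice into two-dimensional sheets; we cut it into products of three chains, which removes the logarithms and gives the correct dependence on $d$. Signals with many pieces were used to prove suboptimality of least squares in convex regression by \citet{KGGS2024}, and \citet{PN2024} showed that isotonic least squares can be suboptimal when the noise level is large. Our sieve is a form of dyadic CART \citep{Donoho1997}, and its approximation theory is in the tradition of \citet{BS1967} and \citet{CDPX1999}.

Section~\ref{Sec:Fixed} contains the results for lattice designs and Section~\ref{Sec:Random} those for random designs. They are proved in Sections~\ref{Sec:ProofFixed} and~\ref{Sec:ProofRandom} respectively, with the help of lemmas collected in Section~\ref{Sec:Appendix}.

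\subsection{Notation}
We write $B_\infty(V)$ for the set of vectors or functions bounded in absolute value by $V$, $\vol$ for Lebesgue measure, $\Pn$ for the empirical measure of the design, and $\log_+t:=\log(t\vee e)$. The relation $a\lesssim b$ means that $a\leq Cb$ for a universal constant $C$, and $a\asymp b$ means that $a\lesssim b\lesssim a$. Subscripts indicate parameters on which the constants may depend. A \emph{chain} is a totally ordered set, an \emph{antichain} is a set of pairwise incomparable points, and $U$ is an \emph{upper set} if $y\in U$ whenever $y\succeq x$ for some $x\in U$. A \emph{hyperrectangle} is a product of intervals, and a \emph{box} is a product of finite intervals of integers. We put $\rho:=d^{-1/2}n^{-1/d}$ and
\[
\psi_d(t):=\begin{cases}t^{1/2}\log_+^{3/4}t&\text{if $d=2$,}\\ t^{1-1/d}&\text{if $d\geq3$,}\end{cases}
\qquad
\varphi_d(t):=\begin{cases}\log_+^{7/2}t&\text{if $d=2$,}\\ t^{1-2/d}&\text{if $d\geq3$.}\end{cases}
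\]
Each of these functions $h$ is non-decreasing and satisfies
\begin{equation}
\label{Eq:QuasiConcave}
h(y)\lesssim h(x)(1+y/x)\qquad\text{for $x>0$ and $y\geq0$.}
\end{equation}
We will often use the following consequence of Jensen's inequality: if $\log\E e^{\lambda Z_j}\leq a$ for $j=1,\ldots,M$ and some $\lambda>0$, then
\begin{equation}
\label{Eq:Maximal}
\E\max_{j\leq M}Z_j\leq(a+\log M)/\lambda.
\end{equation}

\section{Fixed lattice design}
\label{Sec:Fixed}

\subsection{Worst-case risk and minimax risk}

Our main theorem gives the order of the worst-case risk of least squares in all three parameters of the problem.

\begin{thm}
\label{Thm:Worst}
For all $d\geq2$, $n_1\geq2$ and $V>0$, we have, with universal constants,
\[
\sup_{\theta_0\in\M(\Lat_{d,n})\cap B_\infty(V)}R(\hat\theta_n,\theta_0)\asymp
\begin{cases}
\displaystyle\min\biggl\{1,\ \frac{V}{n^{1/2}}\log_+^{3/4}\Bigl(\frac{n^{1/2}}{V}\Bigr)+\frac{\log^{7/2}n}{n}\biggr\}&\text{if $d=2$,}\\[14pt]
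\displaystyle\min\biggl\{1,\ \frac{V}{d^{1/2}n^{1/d}}+\frac{1}{dn^{2/d}}\biggr\}&\text{if $d\geq3$.}
\end{cases}
\]
\end{thm}

The case $V=1$ is~\eqref{Eq:Main}. No relation between $n_1$ and $d$ is required, so the theorem covers the Boolean cube $\{1,2\}^d$, where the rate for $V=1$ is $d^{-1/2}$. A general noise level is handled by rescaling. The next result provides the benchmark against which Theorem~\ref{Thm:Worst} should be judged.

\begin{thm}
\label{Thm:Minimax}
For all $d\geq2$, $n_1\geq2$ and $V\geq1$, we have, with universal constants,
\[
\inf_{\check\theta_n}\ \sup_{\theta_0\in\M(\Lat_{d,n})\cap B_\infty(V)}R(\check\theta_n,\theta_0)\asymp\min\biggl\{1,\frac{V}{d^{1/2}n^{1/d}}\biggr\},
\]
where $\check\theta_n$ ranges over all estimators.
\end{thm}

Up to constants depending on $d$, the lower bound here and the upper bound for $d\geq3$ are known \citep{HWCS2019,DZ2020}. The new assertions are the dependence on $d$ and the upper bound for $d=2$.

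Thus, for fixed $V\geq1$, least squares is rate optimal if $d\geq3$ and is not if $d=2$. In the latter case, a signal that attains the worst-case rate is a staircase, constant on each cell of a square grid. Within each cell the estimator fits the noise along rough monotone curves, and the gain from doing so outweighs the cost of missing the steps. The proof shows that constraining the estimator to lie in $B_\infty(V)$ does not help.

\subsection{Statistical dimension and sharp oracle inequality}

The \emph{statistical dimension} of $\M(S)$ is $\delta(S):=\E\|\Pi_{\M(S)}\epsilon\|_2^2$, where $\epsilon$ is a standard Gaussian vector indexed by $S$ and $\Pi$ denotes Euclidean projection \citep{ALMT2014}. In particular, $\delta(\Lat_{d,n})/n$ is the risk of least squares at any constant signal.

\begin{thm}
\label{Thm:StatDim}
For all $n_1\geq2$, we have, with universal constants,
\[
\delta(\Lat_{d,n})\asymp\begin{cases}\log^{7/2}n&\text{if $d=2$,}\\ d^{-1}n^{1-2/d}&\text{if $d\geq3$.}\end{cases}
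\]
\end{thm}

Table~\ref{Tab:Summary} compares this with the bounds of \citet{CGS2018} and \citet{HWCS2019}.

\begin{table}[htbp]
\centering
\caption{The statistical dimension $\delta(\Lat_{d,n})$.}
\label{Tab:Summary}
\medskip
\begin{tabular}{cccc}
$d$&earlier lower bound&earlier upper bound&exact order\\
\hline\\[-10pt]
$2$&$c\log^2n$&$C\log^8n$&$\log^{7/2}n$\\[4pt]
$\geq3$&$c_dn^{1-2/d}$&$Cn^{1-2/d}\log^8n$&$d^{-1}n^{1-2/d}$
\end{tabular}
\end{table}

Let $\M^{(k)}(\Lat_{d,n})$ consist of those $\theta\in\M(\Lat_{d,n})$ for which the lattice can be partitioned into at most $k$ boxes, with $\theta$ constant on each.

\begin{thm}
\label{Thm:Oracle}
There is a universal constant $C$ such that, for all $d\geq2$, $1\leq k\leq n$ and $\theta_0\in\R^{\Lat_{d,n}}$,
\[
R(\hat\theta_n,\theta_0)\leq\inf_{\theta\in\M^{(k)}(\Lat_{d,n})}\frac{\|\theta-\theta_0\|_2^2}{n}+C\,\frac kn\,\varphi_d\Bigl(\frac nk\Bigr).
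\]
Conversely, $\sup_{\theta_0\in\M^{(k)}(\Lat_{d,n})}R(\hat\theta_n,\theta_0)\gtrsim_d(k/n)\varphi_d(n/k)$ for all $1\leq k\leq n$.
\end{thm}

The adaptation rate is therefore exactly $(k/n)^{2/d}$ for $d\geq3$, and exactly $(k/n)\log_+^{7/2}(n/k)$ for $d=2$.

\section{Random design}
\label{Sec:Random}

Now let $X_1,\ldots,X_n$ be independent draws from a distribution $P$ on $[0,1]^d$ whose density takes values in $[m_0,M_0]$, where $0<m_0\leq M_0<\infty$. The least squares criterion determines $\hat f_n$ only at the design points. We allow any measurable rule that extends it to an element of $\F_d$ with values between the smallest and largest fitted values; the extension of \citet{HWCS2019} is one such rule.

\begin{thm}
\label{Thm:RandomWorst}
Let $d\geq2$ and $n\geq2$, and let $Q$ be either $\Pn$ or $P$. Then
\[
\sup_{f_0\in\F_d\cap B_\infty(1)}\E\|\hat f_n-f_0\|_{L_2(Q)}^2\asymp_{d,m_0,M_0}
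\begin{cases}n^{-1/2}\log^{3/4}n&\text{if $d=2$,}\\ n^{-1/d}&\text{if $d\geq3$,}\end{cases}
\]
whereas, with the infimum taken over all estimators,
\[
\inf_{\check f_n}\sup_{f_0\in\F_d\cap B_\infty(1)}\E\|\check f_n-f_0\|_{L_2(Q)}^2\asymp_{d,m_0,M_0}n^{-1/d}.
\]
\end{thm}

Let $\F_d^{(k)}$ be the set of $f\in\F_d$ that are constant on each piece of a partition of $[0,1]^d$ into at most $k$ hyperrectangles.

\begin{thm}
\label{Thm:RandomOracle}
Let $d\geq2$ and $1\leq k\leq n$. For every $f_0\in L_2(P)$,
\[
R(\hat f_n,f_0)\leq\inf_{f\in\F_d^{(k)}}\|f-f_0\|_{L_2(P)}^2+C_{d,m_0,M_0}\,\frac kn\,\varphi_d\Bigl(\frac nk\Bigr).
\]
Conversely, $\sup_{f_0\in\F_d^{(k)}}R(\hat f_n,f_0)\gtrsim_{d,m_0,M_0}(k/n)\varphi_d(n/k)$.
\end{thm}

In contrast with Section~\ref{Sec:Fixed}, we make no claim here about how the constants depend on $d$.

\section{Proofs of results in Section~\ref{Sec:Fixed}}
\label{Sec:ProofFixed}

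For a finite set $S\subset\R^d$ carrying independent standard Gaussian variables $(\epsilon_x)_{x\in S}$, write $\epsilon(U):=\sum_{x\in U\cap S}\epsilon_x$ and define
\begin{align*}
W(S)&:=\max_{\theta\in\M(S)\cap B_\infty(1)}\langle\epsilon,\theta\rangle=\max_{U\text{ upper}}\{2\epsilon(U)-\epsilon(S)\},\\
D(S)&:=\|\Pi_{\M(S)}\epsilon\|_2^2=\Bigl(\max_{\theta\in\M(S),\,\|\theta\|_2\leq1}\langle\epsilon,\theta\rangle\Bigr)^2.
\end{align*}
The second formula for $W(S)$ holds because each $\theta\in\M(S)\cap B_\infty(1)$ is the average of the vectors $2\one_{\{\theta>t\}}-1$ over $t\in[-1,1]$. Let $w(S)$ be the expectation of $W(S)$ over the noise, and recall that $\delta(S)$ is that of $D(S)$. For a hyperrectangle $A\subseteq[0,1]^d$, we write $W(A)$ for $W$ evaluated at the set of design points in $A$. Elementary properties of these quantities are listed in Lemma~\ref{Lemma:Basic}.

Let $g_d(N)$ be the expectation of $W(S)$ when $S$ consists of $N$ independent uniform points in $[0,1]^d$. Lemma~\ref{Lemma:Uniform} states that $g_d(N)\asymp_d\psi_d(N)$. We begin by transferring this estimate to boxes.

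\begin{prop}
\label{Prop:Width}
If $d\in\{2,3\}$ and $B\subset\mathbb{Z}^d$ is a box, then $\E W(B)^2\lesssim\psi_d(|B|)^2$. If $d=2$ and $B$ has sides $a\leq b$, then $w(B)\gtrsim(ab)^{1/2}\log_+^{3/4}a$.
\end{prop}

\begin{proof}
Divide the unit cube into congruent cells indexed by $B$, and draw $N$ independent uniform points, each with its own noise variable. Let $N_c$ be the number of points in cell $c$. Given the points, the sums of the noise over the cells are distributed as $(N_c^{1/2}\epsilon_c)_{c\in B}$.

Take $N=|B|$. An isotonic vector on $B$ defines an increasing function that is constant on cells, so by Jensen's inequality
\[
g_d(N)\geq\E\max_{\theta\in\M(B)\cap B_\infty(1)}\sum_{c\in B}N_c^{1/2}\epsilon_c\theta_c\geq(1-e^{-1})w(B).
\]
The upper bound now follows from Lemmas~\ref{Lemma:Uniform} and~\ref{Lemma:Basic}(b).

For the lower bound, suppose first that $a=b\geq2$, and take $N=a^2\lceil\log a\rceil$. The cells contained in an upper set $U$ of the square form an upper set of $B$. Each of the $2a-1$ diagonals of cells, in the direction $(1,1)$, contains at most one cell that meets both $U$ and its complement. With $Z:=\max_c\sum_{i:X_i\in c}(1\vee|\epsilon_i|)$, it follows that
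\[
g_2(N)\leq\E\max_{\theta\in\M(B)\cap B_\infty(1)}\sum_{c\in B}N_c^{1/2}\epsilon_c\theta_c+4a\,\E Z\leq w(B)\,\E Z^{1/2}+4a\,\E Z.
\]
In the last step we added independent Gaussian variables to raise every conditional variance to $\max_cN_c\leq Z$, and applied Jensen's inequality. By~\eqref{Eq:Maximal} and~\eqref{Eq:MGF} below, $\E Z\lesssim\log a$. Hence $a\log^{5/4}a\lesssim w(B)\log^{1/2}a+a\log a$, which proves the claim for large $a$. For bounded $a$, including $a=1$, use $w(B)\geq(2/\pi)^{1/2}$.

If $b>a$, discard columns so that $a\lfloor b/a\rfloor$ remain, which does not increase $w$, and consider only those $\theta$ that are constant across each of $a$ groups of $\lfloor b/a\rfloor$ consecutive columns. This gives $w(B)\geq\lfloor b/a\rfloor^{1/2}w(\{1,\ldots,a\}^2)$.
\end{proof}

\begin{prop}
\label{Prop:Box}
For every $d\geq2$ and every box $B\subset\mathbb{Z}^d$, we have $\delta(B)\lesssim\varphi_d(|B|)$.
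\end{prop}

\begin{proof}
Suppose first that $d\in\{2,3\}$ and $B=\prod_j\{1,\ldots,a_j\}$. If $\theta$ is isotonic, then so are $\theta\vee0$ and $\theta\wedge0$. Since $B$ has an order-reversing symmetry, it suffices to bound the second moment of the maximum of $\langle\epsilon,\theta\rangle$ over non-positive isotonic $\theta$ with $\|\theta\|_2\leq1$.

Partition $B$ into the boxes
\begin{equation}
\label{Eq:Dyadic}
A_r:=B\cap\prod_{j=1}^d\{2^{r_j},\ldots,2^{r_j+1}-1\},\qquad0\leq r_j\leq\log_2a_j,
\end{equation}
and let $r^-$ have coordinates $(r_j-1)\vee0$. Every point of $A_{r^-}$ lies below every point of $A_r$, we have $|A_r|\leq2^d|A_{r^-}|$, and the map $r\mapsto r^-$ is at most $2^d$-to-one. As $|\theta|$ is decreasing,
\[
\sum_r|A_r|\max_{x\in A_r}\theta_x^2\leq2^d\sum_r\sum_{x\in A_{r^-}}\theta_x^2\leq4^d.
\]
By the Cauchy--Schwarz inequality,
\[
\langle\epsilon,\theta\rangle\leq\sum_rW(A_r)\max_{x\in A_r}|\theta_x|\leq2^d\biggl(\sum_r\frac{W(A_r)^2}{|A_r|}\biggr)^{1/2}.
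\]
Proposition~\ref{Prop:Width} therefore yields $\delta(B)\lesssim\sum_r\psi_d(|A_r|)^2/|A_r|$. For $d=2$, this sum has $O(\log_+^2|B|)$ terms, each at most $\log_+^{3/2}|B|$. For $d=3$, it equals
\[
\sum_r|A_r|^{1/3}\leq\prod_{j=1}^3\ \sum_{0\leq i\leq\log_2a_j}2^{i/3}\lesssim|B|^{1/3}.
\]

If $d>3$, slice $B$ into three-dimensional boxes parallel to its three longest sides. Each slice has $t\geq|B|^{3/d}$ points, so Lemma~\ref{Lemma:Basic}(c) gives $\delta(B)\lesssim(|B|/t)t^{1/3}\leq|B|^{1-2/d}$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:StatDim}]
\underline{Case $d\geq3$.} Write $\Lat_{d,n}=L_1\times L_2\times L_3$, where $L_i=\{1,\ldots,n_1\}^{d_i}$ and $d_i\geq\lfloor d/3\rfloor\geq d/5$. Suppose that each $L_i$ is partitioned into at most $\beta|L_i|$ chains. Products of these chains partition $\Lat_{d,n}$ into $K\leq\beta^3n$ sets $S_\ell$, each order-isomorphic to a three-dimensional box. By Proposition~\ref{Prop:Box} and H\"older's inequality,
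\begin{equation}
\label{Eq:Chains}
\sum_{\ell=1}^K\delta(S_\ell)\lesssim\sum_{\ell=1}^K|S_\ell|^{1/3}\leq K^{2/3}n^{1/3}\leq\beta^2n.
\end{equation}
By Lemma~\ref{Lemma:Ranks}(b) we can take $\beta\lesssim\rho$, and then $\delta(\Lat_{d,n})\lesssim n\rho^2$ by Lemma~\ref{Lemma:Basic}(c). Conversely, Lemma~\ref{Lemma:Ranks}(a) provides an antichain with at least $11n\rho/36$ points, so Lemma~\ref{Lemma:Basic}(a,b) gives $\delta(\Lat_{d,n})\geq w(\Lat_{d,n})^2/n\gtrsim n\rho^2$.

\medskip\noindent\underline{Case $d=2$.} The upper bound is contained in Proposition~\ref{Prop:Box}. For the lower bound we may assume that $n$ is large, since $\delta\geq1$. We refine the dyadic construction that \citet{HWCS2019} used for their lower bound of order $\log^2n$. Take the boxes $A_r$ of~\eqref{Eq:Dyadic} with $B=\Lat_{2,n}$, let $\theta^r$ attain $W(A_r)$, and set
\[
\theta:=2^{-(r_1+r_2)/2}\bigl(-1+\theta^r/10\bigr)\quad\text{on $A_r$.}
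\]
Since $0.9>1.1/\sqrt2$, this vector is isotonic, and $\|\theta\|_2^2\lesssim\log^2n$. There are at least of order $\log^2n$ indices $r$ with $n_1^{1/2}\leq2^{r_j}\leq n_1/2$ for $j=1,2$. By Proposition~\ref{Prop:Width},
\[
\E\langle\epsilon,\theta\rangle=\frac1{10}\sum_r2^{-(r_1+r_2)/2}w(A_r)\gtrsim\log^{11/4}n.
\]
As $\langle\epsilon,\theta\rangle\leq\|\theta\|_2D(\Lat_{2,n})^{1/2}$, we conclude that $\delta(\Lat_{2,n})\gtrsim\log^{7/2}n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Worst}]
Let $\tilde\theta_n$ be obtained by truncating each coordinate of $\hat\theta_n$ to $[-V,V]$, and put $u:=\tilde\theta_n-\theta_0$ and $\gamma^2:=\E\|u\|_2^2/n$. By Lemma~\ref{Lemma:Truncation},
\begin{equation}
\label{Eq:Sandwich}
\gamma^2\leq R(\hat\theta_n,\theta_0)\leq2\gamma^2+\frac{2\delta(\Lat_{d,n})}{n}\qquad\text{and}\qquad n\gamma^2\leq\E\langle\epsilon,u\rangle\leq Vw(\Lat_{d,n}).
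\end{equation}
The risk is at most $1$ because projections are contractions, and at $\theta_0=0$ it equals $\delta(\Lat_{d,n})/n$, whose order is given by Theorem~\ref{Thm:StatDim}. It remains to account for the terms involving $V$.

\medskip\noindent\underline{Upper bound for $d\geq3$.} This follows from~\eqref{Eq:Sandwich}, since $w(\Lat_{d,n})\leq\{n\delta(\Lat_{d,n})\}^{1/2}\lesssim n\rho$.

\medskip\noindent\underline{Lower bound for $d\geq3$.} If $V\leq\rho$, the signal $\theta_0=0$ suffices. The worst-case risk is non-decreasing in $V$, so we may assume that $\rho<V\leq1/\rho$. Let
\[
k:=\lfloor(V/\rho)^{1/2}\rfloor\in[1,1/\rho],\qquad h:=\lceil3/(k\rho)\rceil\leq4/(k\rho),\qquad\Delta:=k\rho/21.
\]
Use the factorisation $\Lat_{d,n}=L_1\times L_2\times L_3$ from the previous proof, and let $s_i(x)$ be the sum of the coordinates of $x$ that belong to $L_i$. By Lemma~\ref{Lemma:Ranks}(a), there are integers $a_i$ such that $a_i<s_i\leq a_i+kh$ for all three values of $i$ on at least $3n/4$ points of the lattice. Let $\tau_i$ be $\lceil(s_i-a_i)/h\rceil$ truncated to $[0,k+1]$, and take
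\[
\theta_0:=\Delta(\tau_1+\tau_2+\tau_3).
\]
Then $\|\theta_0\|_\infty+\Delta/2\leq7k\Delta\leq V$.

Call the level sets of $(\tau_1,\tau_2,\tau_3)$ blocks. On a block $B$ where every $\tau_i$ lies in $[1,k]$, the function $s_1+s_2+s_3$ takes at most $3h$ values, so $B$ contains an antichain with at least $|B|/(3h)$ points. Hence $\sum_Bw(B)\geq(2/\pi)^{1/2}n/(4h)\geq n\Delta$, and Lemma~\ref{Lemma:Truncation}(c) gives
\[
\E\langle\epsilon,u\rangle\geq3n\Delta^2/8.
\]
Next, cut each of the chains in $L_i$ from Lemma~\ref{Lemma:Ranks}(b) into at most $k+2$ chains on which $\tau_i$ is constant. On each product of the resulting chains, $\theta_0$ is constant and so $u$ is isotonic. By Lemma~\ref{Lemma:Basic}(c) and~\eqref{Eq:Chains} with $\beta\lesssim k\rho$, we have $\E\langle\epsilon,u\rangle\lesssim n\gamma k\rho$. Comparing the two bounds gives $\gamma^2\gtrsim k^2\rho^2\gtrsim V\rho$.

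\medskip\noindent\underline{Preliminaries for $d=2$.} Rescale the design into $(0,1]^2$, and extend $\theta_0$ and $\tilde\theta_n$ to functions $f_0$ and $\tilde f_n$ in $\F_2\cap B_\infty(V)$. We also write $u$ for $\tilde f_n-f_0$. For an integer $1\leq k\leq n_1$, divide $(0,1]^2$ into $k^2$ congruent half-open squares, called blocks, and put
\[
N:=n/k^2,\qquad\psi:=\psi_2(N),\qquad B^{\pm}:=B\pm k^{-1}(1,1).
\]
A half-open interval in $(0,1]$ of length $\ell\geq1/n_1$ contains between $n_1\ell/2$ and $2n_1\ell$ multiples of $1/n_1$. So, with $Q:=\Pn$, Proposition~\ref{Prop:Width} shows that
\begin{equation}
\label{Eq:Design}
\E W(B)\gtrsim\psi,\qquad\E W(A)^2\lesssim\psi_2\bigl(n\vol(A)\bigr)^2,\qquad Q(A)\gtrsim\vol(A)
\end{equation}
for all blocks $B$ and all half-open rectangles $A\subseteq(0,1]^2$ with both sides at least $n^{-1/2}$. Define $e_B\geq0$ by $e_B^2:=k^2\int_Bu^2\,\mathrm{d}Q$. Then the $Q$-average of $|u|$ over $B$ is at most $Ce_B$, and $\E\sum_Be_B^2=k^2\gamma^2$.

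\medskip\noindent\underline{Upper bound for $d=2$.} For $V\leq1$, combine~\eqref{Eq:Sandwich} with Proposition~\ref{Prop:Width}. For $V\geq n_1$, the trivial bound suffices. Otherwise, take $k=\lfloor V\rfloor$. Let $b_B^\pm$ be the $Q$-average of $f_0$ over $B^\pm$. When $B^\pm$ lies outside the square, set $b_B^\pm:=\pm V$ and $e_{B^\pm}:=0$. Monotonicity of $\tilde f_n$ implies that
\[
b_B^--Ce_{B^-}\leq\tilde f_n\leq b_B^++Ce_{B^+}\quad\text{on $B$.}
\]
Along each of the $2k-1$ diagonals of blocks, the non-negative differences $b_B^+-b_B^-$ telescope to at most $4V$. The values $b_B^-$ and $f_0(X_i)$ are deterministic, so
\begin{align*}
n\gamma^2\leq\E\langle\epsilon,u\rangle&=\sum_B\E\sum_{i:X_i\in B}\epsilon_i\{\tilde f_n(X_i)-b_B^-\}\\
&\leq\sum_B\E\bigl\{(b_B^+-b_B^-+Ce_{B^+}+Ce_{B^-})W(B)\bigr\}\lesssim kV\psi+k^2\psi\gamma,
\end{align*}
by~\eqref{Eq:Design} and the Cauchy--Schwarz inequality. With $L:=\log_+^{3/4}N$, this gives $\gamma^2\lesssim VLn^{-1/2}+k^2L^2/n$. Since $k\leq V$ and $kL\lesssim kN^{1/2}=n^{1/2}$, the first term dominates. Finally, $L\asymp\log_+^{3/4}(n^{1/2}/V)$.

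\medskip\noindent\underline{Lower bound for $d=2$.} Put $T:=n^{1/2}/V$. We must show that the worst-case risk is at least of order $\min(1,T^{-1}\log_+^{3/4}T)$. Let $T_0$ be a large universal constant, to be fixed below. We first dispose of two extreme cases.
\begin{itemize}
\item Suppose that $T<T_0$. If $V\geq1$, use the lower bound in Theorem~\ref{Thm:Minimax}, whose proof does not rely on the present theorem. If $V<1$, then $n<T_0^2$, and the risk at zero is at least $T_0^{-2}$.
\item Suppose that $T\log_+^{3/4}T>n$. Treating $T\leq n$ and $T>n$ separately, we find that $T^{-1}\log_+^{3/4}T\leq n^{-1}\log^{3/2}n$, so the risk at zero again suffices.
\end{itemize}

In the remaining case, take
\[
k:=\Bigl\lfloor\bigl\{n/(T\log_+^{3/4}T)\bigr\}^{1/2}\Bigr\rfloor\geq1,\qquad\Delta:=c_0\psi/N,\qquad f_0(x):=\Delta\bigl(\lceil kx_1\rceil+\lceil kx_2\rceil\bigr).
\]
Then $N\geq T$ and $N\asymp T\log_+^{3/4}T$, so that $k\Delta\asymp c_0V$ and $\Delta^2\asymp c_0^2T^{-1}\log_+^{3/4}T$. Fix the constant $c_0>0$ small enough that $3k\Delta\leq V$ and $\E W(B)\geq N\Delta$ for all blocks. Lemma~\ref{Lemma:Truncation}(c) then gives
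\begin{equation}
\label{Eq:Gain}
\E\langle\epsilon,u\rangle\geq3n\Delta^2/8=(3c_0/8)k^2\psi\Delta.
\end{equation}
We now show that such a large value is impossible unless $\gamma\gtrsim\Delta$.

Let $\eta\in(0,1/4)$, and suppose that $T_0\geq\eta^{-2}$. Constants in the rest of this proof do not depend on $\eta$ unless indicated. Cut each side of each block $B$ in the proportions $\eta:1-2\eta:\eta$. This produces a central square $B^\circ$ and eight outer rectangles, all with sides at least $n^{-1/2}$. Let $Z_B$ be the sum of $W(A)$ over the outer rectangles $A$. Each of these has area at most $\eta/k^2$, so~\eqref{Eq:Design} gives
\[
\E Z_B^2\lesssim\eta\psi^2,\qquad\E W(B^\circ)^2\lesssim\psi^2.
\]
The function $u$ is increasing on each block, because $f_0$ is constant there. Consequently,
\begin{equation}
\label{Eq:Split}
\langle\epsilon,u\rangle\leq\sum_B\Bigl\{W(B^\circ)\sup_{B^\circ}|u|+Z_B\sup_B|u|\Bigr\}.
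\end{equation}
On $B^\circ$, the values of $u$ lie between its $Q$-averages over the lower left and upper right corner squares of $B$, which have area $\eta^2/k^2$. Hence $\sup_{B^\circ}|u|\lesssim e_B/\eta$. If $B^+$ and $B^-$ are both blocks, then $u(y)-2\Delta\leq u(x)\leq u(z)+2\Delta$ for all $y\in B^-$, $x\in B$ and $z\in B^+$, so
\[
\sup_B|u|\lesssim\Delta+e_{B^-}+e_{B^+}.
\]
There are at most $4k$ other blocks, and on these $|u|\leq2V\lesssim k\Delta$. Substituting these bounds into~\eqref{Eq:Split} and applying the Cauchy--Schwarz inequality, we obtain
\begin{equation}
\label{Eq:Cost}
\E\langle\epsilon,u\rangle\leq Ck^2\psi\bigl(\eta^{1/2}\Delta+\eta^{-1}\gamma\bigr).
\end{equation}
Choose $\eta$ so that $C\eta^{1/2}\leq c_0/8$, and set $T_0:=\eta^{-2}$. Then~\eqref{Eq:Gain} and~\eqref{Eq:Cost} imply that $\gamma^2\gtrsim\Delta^2\asymp T^{-1}\log_+^{3/4}T$.
\end{proof}

To prove the upper bound in Theorem~\ref{Thm:Minimax} for $d=2$, we introduce a sieve. A \emph{dyadic partition with $j$ splits} is obtained from $(0,1]^2$ by $j$ operations, each of which divides one of the current squares into four congruent half-open squares. It has $3j+1$ cells. Such a partition is encoded by recording, in depth-first order, whether each of the $4j+1$ squares encountered is split. This code is prefix-free, so there are at most $2^{4K+1}$ partitions with at most $K$ splits. Let $\mathcal{S}_{K,V}$ be the set of functions bounded by $V$ that are constant on the cells of one of these partitions.

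\begin{prop}
\label{Prop:Sieve}
Let $d=2$, $V\geq1$ and $K=\lceil Vn^{1/2}\rceil$, and let $\check f_n$ minimise the residual sum of squares over $\mathcal{S}_{K,V}$. For every $f_0\in\F_2\cap B_\infty(V)$, we have $R(\check f_n,f_0)\lesssim Vn^{-1/2}$ under the lattice design, and $R(\check f_n,f_0)\lesssim M_0Vn^{-1/2}$ under the random design of Section~\ref{Sec:Random}.
\end{prop}

\begin{proof}
Lemma~\ref{Lemma:Tree} with $\lambda=32V/K$ gives a partition with at most $K$ splits, such that $f_0$ varies by at most $\lambda/\ell$ on every cell of side $\ell$. Define $f_*\in\mathcal{S}_{K,V}$ on each cell to be the value of $f_0$ at a fixed point of that cell. For the lattice design, choose a design point whenever the cell contains one. Cells with at most one lattice point then contribute no error, and every other cell has $\Pn$-measure at most $4\ell^2$. For the random design, each cell has $P$-measure at most $M_0\ell^2$. Taking $M_0=4$ in the lattice case, we have in both cases
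\begin{equation}
\label{Eq:Approx}
\E\|f_*-f_0\|_{L_2(\Pn)}^2\leq M_0(3K+1)\lambda^2\lesssim M_0V^2/K.
\end{equation}

The difference $\check f_n-f_*$ is constant on the cells of a partition with at most $2K$ splits. Given the design, its vector of values thus lies in one of at most $2^{8K+1}$ fixed subspaces, each of dimension at most $6K+1$. Let $Z$ be the largest squared norm of the projection of $\epsilon$ onto one of these subspaces. Since $\E e^{\chi_p^2/4}=2^{p/2}$, the bound~\eqref{Eq:Maximal} gives $\E Z\lesssim K$. By the definition of $\check f_n$,
\[
\|\check f_n-f_0\|_{L_2(\Pn)}^2\leq\|f_*-f_0\|_{L_2(\Pn)}^2+2(Z/n)^{1/2}\|\check f_n-f_*\|_{L_2(\Pn)}.
\]
It follows that $\|\check f_n-f_0\|_{L_2(\Pn)}^2\lesssim\|f_*-f_0\|_{L_2(\Pn)}^2+Z/n$, and hence that $R(\check f_n,f_0)\lesssim M_0V^2/K+K/n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Minimax}]
The estimator $Y$ has risk $1$. The upper bound of order $V\rho$ follows from the upper bound in Theorem~\ref{Thm:Worst} if $d\geq3$, and from Proposition~\ref{Prop:Sieve} if $d=2$.

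For the lower bound, let $s(x):=\sum_jx_j$, let $I$ be the set of integers in Lemma~\ref{Lemma:Ranks}(a) with $p=d$, and put $k:=\min(\lfloor V\rfloor,|I|)$. Let $t_1<\cdots<t_k$ be the $k$ elements of $I$ with the largest level sets $\{s=t_j\}$. Together these level sets contain at least $11nk/(12|I|)\gtrsim n\min(1,V\rho)$ points. Draw the coordinates of $\theta_0$ on these sets independently, uniformly from $\{j-1,j\}$ on $\{s=t_j\}$. At every other point $x$, set $(\theta_0)_x:=|\{j:t_j<s(x)\}|$. Every realisation belongs to $\M(\Lat_{d,n})\cap B_\infty(V)$. Each random coordinate contributes the same positive universal constant to the total Bayes squared error, and the minimax risk is at least the Bayes risk.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:Oracle}]
If at most $k$ boxes $S_\ell$ partition the lattice, then Proposition~\ref{Prop:Box} and~\eqref{Eq:QuasiConcave} give
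\begin{equation}
\label{Eq:Pieces}
\sum_\ell\delta(S_\ell)\lesssim\sum_\ell\varphi_d(|S_\ell|)\lesssim\varphi_d(n/k)\sum_\ell\bigl(1+k|S_\ell|/n\bigr)\leq2k\varphi_d(n/k).
\end{equation}
The oracle inequality follows from Lemma~\ref{Lemma:Basic}(d).

For the converse, let $b:=\lceil n_1/\lfloor k^{1/d}\rfloor\rceil$, so that $b^d\asymp_dn/k$, and let $\theta_x:=\sum_j\lceil x_j/b\rceil$. This vector is constant on each of at most $k$ boxes, of which $\lfloor n_1/b\rfloor^d\gtrsim_dk$ are cubes of side $b$. Each such cube has statistical dimension at least $c_d\varphi_d(n/k)$, by Theorem~\ref{Thm:StatDim} if $b\geq2$ and trivially if $b=1$. Now apply Lemma~\ref{Lemma:Basic}(e).
\end{proof}

\section{Proofs of results in Section~\ref{Sec:Random}}
\label{Sec:ProofRandom}

Throughout this section, constants may depend on $d$, $m_0$ and $M_0$. Write $\X:=\{X_1,\ldots,X_n\}$ and $\kappa:=M_0/m_0$. Conditionally on the number of design points in a hyperrectangle of positive volume, these points are independent, and an order-preserving rescaling turns their law into one on $[0,1]^d$ with density in $[1/\kappa,\kappa]$. We also use the fact that a binomial variable with mean $\mu$ is at least $\lfloor\mu\rfloor$ with probability at least $1/2$, and is positive with probability at least $1-e^{-\mu}$.

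\begin{prop}
\label{Prop:RandomWidth}
If $A\subseteq[0,1]^d$ is a hyperrectangle with $t:=n\vol(A)\geq1$, then $\E W(A)\gtrsim\psi_d(t)$ and $\E W(A)^2\lesssim\psi_d(t)^2$.
\end{prop}

\begin{proof}
For a density $p$ on $[0,1]^d$, let $G_p(N)$ be the expectation of $W$ for a sample of size $N$ from $p$. If $p\geq q/\kappa$ for another density $q$, then $p$ is a mixture in which $q$ has weight $1/\kappa$. A sample of size $N'\geq\kappa N$ from $p$ therefore includes at least $N$ draws from this component with probability at least $1/2$, and Lemma~\ref{Lemma:Basic}(a) gives $G_p(N')\geq G_q(N)/2$. When $1/\kappa\leq p\leq\kappa$, we can compare $p$ with the uniform density in both directions. Together with Lemma~\ref{Lemma:Uniform} and the bound $G_p(N)\geq(2/\pi)^{1/2}$, this shows that $G_p(N)\asymp\psi_d(N)$ for all $N\geq1$.

Hence $\E W(A)\asymp\E\psi_d(|\X\cap A|)\asymp\psi_d(t)$, where the last step uses~\eqref{Eq:QuasiConcave} and the binomial facts above. Deleting $(X_i,\epsilon_i)$ changes $W(A)$ by at most $|\epsilon_i|\one_A(X_i)$. By the Efron--Stein inequality, $\mathrm{Var}\,W(A)\leq nP(A)\lesssim\psi_d(t)^2$.
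\end{proof}

\begin{prop}
\label{Prop:RandomStatDim}
For all $n\geq1$, we have $\E\,\delta(\X)\asymp\varphi_d(n)$. Moreover, there is an event $\Omega$, determined by $\X$, with $\mathbb{P}(\Omega^c)\lesssim n^{-3}$, on which
\begin{equation}
\label{Eq:Norms}
\|f\|_{L_2(P)}^2\lesssim\|f\|_{L_2(\Pn)}^2+\|f\|_\infty^2\,n^{-1}\log_+^dn\qquad\text{for all $f\in\F_d$.}
\end{equation}
\end{prop}

\begin{proof}
We may assume that $n$ is large. As in Proposition~\ref{Prop:Box}, it suffices for the upper bounds to consider non-positive $f\in\F_d$: the positive part is treated by reflecting the cube, and we intersect the two events that result.

For $r\in\mathbb{N}^d$, let $A_r:=\prod_j(2^{-r_j},2^{-r_j+1}]$ and $r':=r+(1,\ldots,1)$. Define
\[
\mathcal{R}:=\bigl\{r:n\vol(A_r)\geq2^{d+5}m_0^{-1}\log n\bigr\},\qquad H:=[0,1]^d\setminus\bigcup_{r\in\mathcal{R}}A_r.
\]
There are at most $s^{d-1}$ indices $r$ with $\vol(A_r)=2^{-s}$. Hence $|\mathcal{R}|\lesssim\log^dn$ and $nP(H)\lesssim\log^dn$; also $|\mathcal{R}|\leq n$. For $r\in\mathcal{R}$ we have $nP(A_{r'})\geq32\log n$. By Chernoff's inequality, the event $\Omega$ on which $\Pn(A_{r'})\geq P(A_{r'})/2$ for all $r\in\mathcal{R}$ has probability at least $1-n^{-3}$. Every point of $A_{r'}$ lies below every point of $A_r$, and $|f|$ is decreasing, so on $\Omega$,
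\begin{equation}
\label{Eq:Hardy}
\sum_{r\in\mathcal{R}}\vol(A_r)\sup_{A_r}f^2\lesssim\sum_{r\in\mathcal{R}}\int_{A_{r'}}f^2\,\mathrm{d}\Pn\leq\|f\|_{L_2(\Pn)}^2.
\end{equation}
This proves~\eqref{Eq:Norms}. If $\sum_if(X_i)^2\leq1$, then~\eqref{Eq:Hardy} and the Cauchy--Schwarz inequality also show that, on $\Omega$,
\[
\sum_{i=1}^n\epsilon_if(X_i)\lesssim\biggl(\sum_{r\in\mathcal{R}}\frac{W(A_r)^2}{n\vol(A_r)}\biggr)^{1/2}+\biggl(\sum_{i:X_i\in H}\epsilon_i^2\biggr)^{1/2}.
\]
Off $\Omega$ we use $\delta(\X)\leq n$. By Proposition~\ref{Prop:RandomWidth},
\[
\E\,\delta(\X)\lesssim\sum_{r\in\mathcal{R}}\frac{\psi_d\bigl(n\vol(A_r)\bigr)^2}{n\vol(A_r)}+\log^dn.
\]
For $d=2$, the right-hand side is $O(\log^{7/2}n)$. For $d\geq3$, it is $O(n^{1-2/d})$, because $\sum_r\vol(A_r)^{1-2/d}<\infty$.

For the lower bound when $d\geq3$, note that $\E\,\delta(\X)\geq\{\E W(\X)\}^2/n\gtrsim n^{1-2/d}$. When $d=2$, let $J:=\lceil(\log_2n)/4\rceil$, and partition $[0,1]$ into $I_j:=(2^{-j},2^{-j+1}]$ for $1\leq j<J$ and $I_J:=[0,2^{-J+1}]$. On the design points in $I_i\times I_j$, set
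\[
\theta:=2^{(i+j)/2}\bigl(-1+\theta^{ij}/10\bigr),
\]
where $\theta^{ij}$ attains $W(I_i\times I_j)$. As before, $\theta$ is isotonic, and $\E\|\theta\|_2^2\lesssim nJ^2$. Since $n\vol(I_i\times I_j)\gtrsim n^{1/2}$, Proposition~\ref{Prop:RandomWidth} gives $\E\langle\epsilon,\theta\rangle\gtrsim J^2n^{1/2}\log^{3/4}n$. Therefore $\E\,\delta(\X)\geq(\E\langle\epsilon,\theta\rangle)^2/\E\|\theta\|_2^2\gtrsim\log^{7/2}n$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:RandomWorst}]
Let $\tilde f_n$ be the truncation of $\hat f_n$ to $[-1,1]$, and put $u:=\tilde f_n-f_0$ and $h:=\hat f_n-\tilde f_n$. Note that $h\in\F_d$ and $|u|\leq|\hat f_n-f_0|$.

\medskip\noindent\underline{Upper bound for least squares.} By Lemma~\ref{Lemma:Truncation} and Propositions~\ref{Prop:RandomWidth} and~\ref{Prop:RandomStatDim},
\[
\E\|u\|_{L_2(\Pn)}^2\lesssim\psi_d(n)/n,\qquad\E\|h\|_{L_2(\Pn)}^2\lesssim\varphi_d(n)/n.
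\]
This settles the case $Q=\Pn$. For $Q=P$, let $\xi_1,\ldots,\xi_n$ be independent random signs. Symmetrisation and the contraction inequality \citep[Theorem~4.12]{LT1991}, applied to the maps $t\mapsto\{t-f_0(X_i)\}^2$, which are $4$-Lipschitz on $[-1,1]$, give
\[
\E\|u\|_{L_2(P)}^2-\E\|u\|_{L_2(\Pn)}^2\lesssim\frac1n\,\E\sup_{f\in\F_d\cap B_\infty(1)}\sum_{i=1}^n\xi_if(X_i)\lesssim\frac{\E W(\X)}{n}\lesssim\frac{\psi_d(n)}{n}.
\]
The middle step is Jensen's inequality. By our convention on the extension of $\hat f_n$, we have $\|h\|_\infty^2\leq\sum_ih(X_i)^2\leq D(\X)$. Thus~\eqref{Eq:Norms} yields
\[
\E\|h\|_{L_2(P)}^2\lesssim\varphi_d(n)n^{-1}\log_+^dn+n\mathbb{P}(\Omega^c)\lesssim n^{-1/d}.
\]

\medskip\noindent\underline{Minimax lower bound.} We use the antichain construction of \citet{HWCS2019}. Divide the cube into $q^d$ congruent cells, where $q:=\lceil(2M_0n)^{1/d}\rceil$, and choose a level set of the sum of the cell indices that contains at least of order $q^{d-1}$ cells. Let $f_0$ be $-1$ below this level and $1$ above it, and give it independent random signs on the cells of the level. Then $f_0\in\F_d\cap B_\infty(1)$. Each cell $A$ satisfies $1\lesssim nP(A)\leq1/2$, so it contains exactly one design point with probability bounded away from zero. On this event $Q(A)\gtrsim1/n$ for both choices of $Q$, and the posterior variance of the sign on $A$ has as its mean a positive universal constant. The Bayes risk is therefore at least of order $q^{d-1}/n\asymp n^{-1/d}$. For $d\geq3$, the proof is now complete.

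\medskip\noindent\underline{Lower bound for least squares when $d=2$.} By the minimax lower bound, we may assume that $n$ is large. We apply the argument from~\eqref{Eq:Gain} to~\eqref{Eq:Cost}, with $V=1$, $T=n^{1/2}$ and $\gamma^2:=\E\|u\|_{L_2(Q)}^2$. That argument used the design only through~\eqref{Eq:Design}, for the blocks and their nine subrectangles. The first two bounds in~\eqref{Eq:Design} hold by Proposition~\ref{Prop:RandomWidth}, and the third holds for $Q=P$. This deals with the population loss.

For $Q=\Pn$, let $\Omega'$ be the event that $\Pn(A)\geq m_0\vol(A)/2$ for all $9k^2$ subrectangles $A$. Since $N\geq n^{1/2}$, Chernoff's inequality shows that $\Omega'$ fails with probability at most $9n\exp(-m_0\eta^2n^{1/2}/8)$. On $\Omega'$ the bounds that follow~\eqref{Eq:Split} remain valid, and off $\Omega'$ we use $\langle\epsilon,u\rangle\leq2\sum_i|\epsilon_i|$. So~\eqref{Eq:Cost} holds with an additional term that tends to zero for fixed $\eta$. As $k^2\psi\Delta\geq c_0$, this term is negligible for large $n$, and again $\gamma^2\gtrsim\Delta^2\asymp n^{-1/2}\log^{3/4}n$.

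\medskip\noindent\underline{Minimax upper bound when $d=2$.} For $Q=\Pn$, this is Proposition~\ref{Prop:Sieve} with $V=1$. For $Q=P$, keep the notation of that proof and put $v:=\check f_n-f_*$. By~\eqref{Eq:Approx}, it suffices to show that $\E\|v\|_{L_2(P)}^2\lesssim n^{-1/2}$, and we know that $\E\|v\|_{L_2(\Pn)}^2\lesssim n^{-1/2}$. Let $\mathcal{E}$ be the collection of all unions of cells of a dyadic partition with at most $2K$ splits, so that $|\mathcal{E}|\leq2^{14K+2}$. Integrating over the level sets of $v^2\leq4$ gives
\[
\|v\|_{L_2(P)}^2\leq2\|v\|_{L_2(\Pn)}^2+8\max_{E\in\mathcal{E}}\{P(E)/2-\Pn(E)\}.
\]
Since $1-e^{-1}>1/2$, we have $\E\exp[n\{P(E)/2-\Pn(E)\}]\leq1$ for each $E$. By~\eqref{Eq:Maximal}, the maximum has expectation $O(K/n)=O(n^{-1/2})$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{Thm:RandomOracle}]
Let $f\in\F_d^{(k)}$ be constant on the hyperrectangles $A_\ell$, and put $N_\ell:=|\X\cap A_\ell|$. Applying Proposition~\ref{Prop:RandomStatDim} conditionally on $N_\ell$, and then~\eqref{Eq:QuasiConcave} as in~\eqref{Eq:Pieces}, we get
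\[
\sum_\ell\E\,\delta(\X\cap A_\ell)\lesssim\E\sum_\ell\varphi_d(N_\ell)\lesssim k\varphi_d(n/k).
\]
The oracle inequality follows on applying Lemma~\ref{Lemma:Basic}(d) given the design and taking expectations.

For the converse, divide the cube into $q^d\asymp k$ congruent cubes $A_\ell$, where $q:=\lfloor k^{1/d}\rfloor$, and let $f$ equal on each cube the sum of its $d$ indices. With probability bounded away from zero, $N_\ell\geq1$ and $N_\ell\gtrsim n/k$. Hence $\E\,\delta(\X\cap A_\ell)\gtrsim\varphi_d(n/k)$ by Proposition~\ref{Prop:RandomStatDim}. Take $f_0=tf$, let $t\to\infty$, and apply Lemma~\ref{Lemma:Basic}(e) and Fatou's lemma.
\end{proof}

\section{Appendix: proofs of ancillary results}
\label{Sec:Appendix}

The first two lemmas hold for any non-empty finite set $S\subset\R^d$. In them, $Y=\theta_0+\epsilon$ and $\hat\theta:=\Pi_{\M(S)}Y$. Most of the first lemma is standard; see \citet{ALMT2014} and, for part (d), \citet{Bellec2018}.

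\begin{lemma}
\label{Lemma:Basic}
Let $S_1,\ldots,S_K$ be a partition of $S$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item If $S'\subseteq S$, then $w(S')\leq w(S)$. If $S'$ is an antichain, then $w(S')=(2/\pi)^{1/2}|S'|$.
\item We have $\E W(S)^2\leq w(S)^2+|S|$, $w(S)^2\leq|S|\delta(S)$ and $1\leq\delta(S)\leq|S|$.
\item If $v\in\R^S$ is isotonic on each $S_\ell$, then $\langle\epsilon,v\rangle\leq\|v\|_2\{\sum_\ell D(S_\ell)\}^{1/2}$. In particular, $\delta(S)\leq\sum_\ell\delta(S_\ell)$.
\item If $\theta\in\M(S)$ is constant on each $S_\ell$, then $\E\|\hat\theta-\theta_0\|_2^2\leq\|\theta-\theta_0\|_2^2+\sum_\ell\delta(S_\ell)$ for every $\theta_0\in\R^S$.
\item Suppose in addition that $\theta_x<\theta_y$ whenever $x\preceq y$ lie in different pieces. If $\theta_0=t\theta$, then $\liminf_{t\to\infty}\E\|\hat\theta-\theta_0\|_2^2\geq\sum_\ell\delta(S_\ell)$.
\end{enumerate}
\end{lemma}

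\begin{proof}
(a) Any $\theta\in\M(S')\cap B_\infty(1)$ extends to an element of $\M(S)\cap B_\infty(1)$ through $x\mapsto\max(\{-1\}\cup\{\theta_y:y\in S',\,y\preceq x\})$. Extend a maximiser for $S'$; the noise outside $S'$ then contributes mean zero. On an antichain, $W$ is the sum of the $|\epsilon_x|$.

(b) The first bound is the Gaussian Poincar\'e inequality, since $W(S)$ is an $|S|^{1/2}$-Lipschitz function of $\epsilon$. The second follows from $W(S)^2\leq|S|D(S)$. The third holds because $\M(S)$ contains the constant vectors and projections are contractions.

(c) Apply the definition of $D$ on each piece, and then the Cauchy--Schwarz inequality.

(d) The inequality $\langle Y-\hat\theta,\theta-\hat\theta\rangle\leq0$ can be rewritten as
\[
\|\hat\theta-\theta_0\|_2^2\leq\|\theta-\theta_0\|_2^2+2\langle\epsilon,\hat\theta-\theta\rangle-\|\hat\theta-\theta\|_2^2.
\]
Now apply (c) with $v=\hat\theta-\theta$.

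(e) The projection of $Y$ onto the larger cone of vectors that are isotonic on each piece is $t\theta+v$, where $v$ does not depend on $t$ and $\|v\|_2^2=\sum_\ell D(S_\ell)$. For fixed $\epsilon$ and large $t$, this projection lies in $\M(S)$, and so equals $\hat\theta$. Fatou's lemma completes the proof.
\end{proof}

The next lemma starts from the known fact that truncating an isotonic fit gives the bounded isotonic fit; see, for example, \citet{LR2017}.

\begin{lemma}
\label{Lemma:Truncation}
Let $\theta_0\in\M(S)\cap B_\infty(V)$, let $\tilde\theta$ be the coordinatewise truncation of $\hat\theta$ to $[-V,V]$, and put $u:=\tilde\theta-\theta_0$.
\begin{enumerate}[label=\textup{(\alph*)}]
\item The vector $\tilde\theta$ is the projection of $Y$ onto $\M(S)\cap B_\infty(V)$, and $\|\hat\theta-\tilde\theta\|_2^2\leq D(S)$.
\item We have $\|u\|_2\leq\|\hat\theta-\theta_0\|_2$, $\|u\|_2^2\leq\langle\epsilon,u\rangle$ and $\E\langle\epsilon,u\rangle\leq Vw(S)$.
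\item Suppose that $S$ is partitioned into blocks $B$ on which $\theta_0$ is constant, that $(\theta_0)_y-(\theta_0)_x\geq\Delta>0$ whenever $x\preceq y$ lie in different blocks, and that $\|\theta_0\|_\infty+\Delta/2\leq V$. Then
\[
\E\langle\epsilon,u\rangle\geq\frac\Delta2\sum_Bw(B)-\frac{|S|\Delta^2}{8}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
(a) We have $\langle Y-\hat\theta,\theta\rangle\leq0$ for all $\theta\in\M(S)$, with equality at $\hat\theta$. The vectors $\tilde\theta$ and $h:=\hat\theta-\tilde\theta$ are both isotonic and sum to $\hat\theta$, so both are orthogonal to $Y-\hat\theta$. For $\theta\in B_\infty(V)$, every term of $\langle h,\theta-\tilde\theta\rangle$ is non-positive. Hence, for $\theta\in\M(S)\cap B_\infty(V)$,
\[
\langle Y-\tilde\theta,\theta-\tilde\theta\rangle=\langle Y-\hat\theta,\theta\rangle+\langle h,\theta-\tilde\theta\rangle\leq0,
\]
which identifies $\tilde\theta$ as the projection. Moreover,
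\[
\|h\|_2^2\leq\|h\|_2^2+\langle h,\tilde\theta-\theta_0\rangle=\langle h,\hat\theta-\theta_0\rangle=\langle h,\epsilon\rangle\leq\|h\|_2D(S)^{1/2}.
\]

(b) The first bound holds coordinatewise. The second is the projection inequality above with $\theta=\theta_0$, and the third follows from $\E\langle\epsilon,u\rangle=\E\langle\epsilon,\tilde\theta\rangle$.

(c) On each block $B$, let $v$ be $\Delta/2$ times a vector that attains $W(B)$. Then $\theta_0+v\in\M(S)\cap B_\infty(V)$, so $\|\epsilon-u\|_2\leq\|\epsilon-v\|_2$ by (a). Thus $\langle\epsilon,u\rangle\geq\langle\epsilon,v\rangle-\|v\|_2^2/2$, and we take expectations.
\end{proof}

We will need the following result, known as the up-right matching theorem. Place $N\geq1$ independent uniform points in $[0,1]^2$, give them independent uniform signs, and take a maximum matching in which a negative point $x$ may be paired with a positive point $y$ only if $x\preceq y$. Then the expected number $\mu(N)$ of unmatched points satisfies
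\begin{equation}
\label{Eq:Matching}
\mu(N)\asymp N^{1/2}\log_+^{3/4}N.
\end{equation}
The lower bound is due to \citet{Shor1986} and the upper bound to \citet{LS1989}; see also \citet{RT1988} and \citet{CS1991}. For $d\geq3$, the estimate in the next lemma is of the type established by \citet{Han2021}, and we include a short direct proof.

\begin{lemma}
\label{Lemma:Uniform}
For all $d\geq2$ and $N\geq1$, we have $g_d(N)\asymp_d\psi_d(N)$.
\end{lemma}

\begin{proof}
\underline{Case $d=2$.} Let $S$ be the sample and $\xi$ its vector of signs. By the deficiency form of Hall's theorem, the number of unmatched negative points is $\max_U\{-\xi(U)\}$, where $U$ ranges over upper sets and $\xi(U)$ is the sum of the signs in $U$. The total number of unmatched points is thus $\max_U\{-2\xi(U)+\xi(S)\}$, which is $W(S)$ with $-\xi$ in place of $\epsilon$. Writing $\epsilon_i=\xi_i|\epsilon_i|$ and applying Jensen's inequality, we get $g_2(N)\geq(2/\pi)^{1/2}\mu(N)$.

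For the reverse bound, write $\epsilon_i=\int_0^\infty\xi_i\one_{\{|\epsilon_i|>t\}}\,\mathrm{d}t$, and let $N_t$ be the number of $i$ with $|\epsilon_i|>t$. By~\eqref{Eq:Matching}, with $\mu(0):=0$,
\[
g_2(N)\leq\int_0^\infty\E\mu(N_t)\,\mathrm{d}t\lesssim\log_+^{3/4}N\int_0^\infty\{N\mathbb{P}(|\epsilon_1|>t)\}^{1/2}\,\mathrm{d}t\lesssim\psi_2(N).
\]

\medskip\noindent\underline{Case $d\geq3$.} For a Borel set $A\subseteq[0,1]^d$ and $0<\lambda\leq1$, the inequality $\log(1+x)\leq x$ gives
\begin{equation}
\label{Eq:MGF}
\log\E e^{\lambda\epsilon(A)}\leq\lambda^2N\vol(A),\qquad\log\E\exp\biggl\{\sum_{i:X_i\in A}(1\vee|\epsilon_i|)\biggr\}\leq6N\vol(A).
\end{equation}
These bounds are valid in every dimension. Partition the cube into half-open dyadic cubes of side $2^{-j}$. For an upper set $U$, let $U_j$ be the union of those contained in $U$, and $\partial_jU$ the union of those that meet both $U$ and its complement. Each diagonal of cubes in the direction $(1,\ldots,1)$ includes at most one cube of $\partial_jU$, so $\vol(\partial_jU)\leq d2^{-j}$.

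Both $U_j$ and $U_j\cup\partial_jU$ correspond to upper sets of $\{1,\ldots,2^j\}^d$. Describing each two-dimensional slice by a lattice path, we see that there are at most $4^{2^{j(d-1)}}$ such sets. With $U_{-1}:=\emptyset$, the set $U_j\setminus U_{j-1}$ is determined by $U_j$ and has volume at most $2d2^{-j}$. Let $J$ be the largest integer with $2^{Jd}\leq N$. For $0\leq j\leq J$, apply~\eqref{Eq:Maximal} and~\eqref{Eq:MGF} with $\lambda=(2^{jd}/N)^{1/2}$ to get
\[
\E\max_U\epsilon(U_j\setminus U_{j-1})\lesssim_dN^{1/2}2^{j(d-2)/2}.
\]
These bounds sum to $O_d(N^{1-1/d})$. Since $U\setminus U_J\subseteq\partial_JU$, the second part of~\eqref{Eq:MGF} gives
\[
\E\max_U\epsilon(U\setminus U_J)\lesssim_d2^{J(d-1)}+N2^{-J}\lesssim_dN^{1-1/d}.
\]
The upper bound follows, because $g_d(N)=2\E\max_U\epsilon(U)$.

For the lower bound, divide the cube into $q^d$ congruent cells, with $q:=\lceil N^{1/d}\rceil$. Some level set of the sum of the cell indices contains at least $q^{d-1}/d$ cells, and each cell is occupied with probability at least $1-e^{-2^{-d}}$. Choosing one point from each occupied cell of this level gives an antichain, and Lemma~\ref{Lemma:Basic}(a) applies.
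\end{proof}

The following facts about the sum of the coordinates are responsible for the factor $d^{-1/2}$ in our rates. They are classical, and we give the proof for completeness.

\begin{lemma}
\label{Lemma:Ranks}
Let $1\leq p\leq d$ and $L:=\{1,\ldots,n_1\}^p$. The level sets of $s(x):=\sum_jx_j$ on $L$ are antichains, and the following hold.
\begin{enumerate}[label=\textup{(\alph*)}]
\item There is a set $I$ of at most $3/\rho$ consecutive integers such that $s(x)\in I$ for at least $11|L|/12$ points $x\in L$.
\item The set $L$ can be partitioned into at most $C|L|/(n_1p^{1/2})$ chains, where $C$ is universal.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Under the uniform distribution on $L$, the variance of $s$ is $p(n_1^2-1)/12\leq\rho^{-2}/12$. Let $I$ consist of the integers within distance $1/\rho$ of the mean, and apply Chebyshev's inequality.

(b) By \citet{BTK1951}, a product of finite chains can be partitioned into symmetric chains, and the number of these equals the size of the largest level set of $s$. We must therefore bound that size. The case $p=1$ is trivial, so suppose that $p\geq2$. Let $Z$ and $Z'$ be independent and uniform on $\{1,\ldots,n_1\}$, with characteristic function $\phi$. If $n_1|t|\leq2\pi$, then
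\[
1-|\phi(t)|^2=\E\bigl\{1-\cos\bigl(t(Z-Z')\bigr)\bigr\}\geq\frac{2t^2}{\pi^2}\E\bigl\{(Z-Z')^2\one_{\{|Z-Z'|\leq n_1/2\}}\bigr\}\gtrsim n_1^2t^2.
\]
If $2\pi/n_1<|t|\leq\pi$, then $|\phi(t)|\leq1/\{n_1|\sin(t/2)|\}\leq\pi/(n_1|t|)$. Hence $|\phi(t)|^2\leq(1+cn_1^2t^2)^{-1}$ on $[-\pi,\pi]$ for a universal $c>0$. By Fourier inversion and Bernoulli's inequality, the proportion of $L$ in any level set is at most
\[
\frac1{2\pi}\int_{-\pi}^\pi|\phi(t)|^p\,\mathrm{d}t\leq\frac1{2\pi}\int_\R\frac{\mathrm{d}t}{1+cpn_1^2t^2/2}\lesssim\frac1{n_1p^{1/2}}.\qedhere
\]
\end{proof}

The last lemma is what removes the logarithm from the bivariate minimax rate. Counting squares separately at each scale would cost a factor equal to the number of scales. Restricting the function to diagonal lines allows us to count all scales together.

\begin{lemma}
\label{Lemma:Tree}
Let $f\in\F_2\cap B_\infty(V)$ and $\lambda>0$. There is a dyadic partition with at most $32V/\lambda$ splits such that $f$ varies by at most $\lambda/\ell$ on each cell of side $\ell$.
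\end{lemma}

\begin{proof}
We start in one dimension. Let $g:\R\to[-V,V]$ be non-decreasing, and let $\nu(I)$ be its increment across a dyadic interval $I$. Fix $\alpha>0$. The quantity $|I|\nu(I)$ at least doubles when $I$ is replaced with its parent. So, for each integer $i\geq0$, the dyadic intervals with $2^i\alpha<|I|\nu(I)\leq2^{i+1}\alpha$ have disjoint interiors. Each of them satisfies $1/|I|\leq\nu(I)/(2^i\alpha)$, and therefore
\begin{equation}
\label{Eq:OneDim}
\sum_{I:\,|I|\nu(I)>\alpha}\frac1{|I|}\leq\sum_{i=0}^\infty\frac{2V}{2^i\alpha}=\frac{4V}{\alpha}.
\end{equation}

Extend $f$ to $\R^2$ by truncating its arguments to $[0,1]$. For a dyadic square $A=(a\ell,(a+1)\ell]\times(b\ell,(b+1)\ell]\subseteq(0,1]^2$, with side $\ell=\ell(A)$, define
\[
\osc(A):=f\bigl((a+1)\ell,(b+1)\ell\bigr)-f(a\ell,b\ell),\qquad J_A:=\bigl[(b-a)\ell,(b-a+1)\ell\bigr)\subseteq[-1,1].
\]
Call $A$ heavy if $\ell(A)\osc(A)>\lambda$. Fix $s\in[-1,1]$ and let $g(t):=f(t,t+s)$. If $s\in J_A$, then monotonicity gives
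\[
g\bigl((a+1)\ell\bigr)-g\bigl((a-1)\ell\bigr)\geq\osc(A).
\]
So if $A$ is also heavy, one of the intervals $[(a-1)\ell,a\ell]$ and $[a\ell,(a+1)\ell]$ satisfies $|I|\nu(I)>\lambda/2$. Each interval arises in this way from at most two squares, because $s$, $\ell$ and $a$ determine $b$. By~\eqref{Eq:OneDim},
\[
\sum_{A\text{ heavy}}\frac{\one_{J_A}(s)}{\ell(A)}\leq\frac{16V}{\lambda}.
\]
Since $J_A$ has length $\ell(A)$, integrating over $s\in[-1,1]$ shows that there are at most $32V/\lambda$ heavy squares. Starting from $(0,1]^2$, split heavy cells until none remains.
\end{proof}

\end{document}
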